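\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ind}{\mathbf{1}}

\title{Down-up chains on cladograms with local rearrangements:\\ a phase transition and new diffusion limits}
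\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We perturb the stationary Aldous chain on $n$-leaf cladograms by nearest neighbour interchanges, or by any other symmetric rearrangement rule of bounded range, and determine all scaling limits on the time scale of $n^2$ leaf moves. There is a phase transition when a fraction of order $n^{-1/2}$ of the steps are rearrangements. Below it, the limit is the Aldous diffusion. At the transition, the chains converge in Gromov--Hausdorff--Prokhorov path space to a new one-parameter family of reversible path-continuous Markov processes, all stationary with the law of the Brownian continuum random tree. Their Dirichlet forms are explicit, and the rule enters through a single constant. Above the transition, the trees at distinct times become independent. As an application, no non-constant continuous function of a metric tree has finite energy for the Aldous diffusion, and the known failure of its strong Markov property cannot be repaired by adding reversible moves.
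\end{abstract}

\section{Introduction}

This paper identifies the scaling limits of the Markov chains on binary trees that combine Aldous's leaf moves \cite{Aldous00} with local rearrangements. We show that the Aldous diffusion is one end of a one-parameter family of evolutions of the Brownian continuum random tree (CRT), and that this family contains all non-degenerate limits on Aldous's time scale. Our starting point is the work of Shi and Winkel \cite{SW} on up-down ordered Chinese restaurant processes, which describe what happens along a single branch of such a tree.

A \emph{cladogram} of size $n\ge3$ is an unrooted non-planar tree with $n$ leaves, labelled by $[n]=\{1,\ldots,n\}$, whose other vertices have degree three. It has $2n-3$ edges, of which $n-3$ are \emph{internal}, that is, not incident to a leaf. We write $\bT_n$ for the set of these trees. Given $r_n\ge0$, consider the continuous-time chain $(X_n(s),s\ge0)$ on $\bT_n$ with the following transitions.
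\begin{itemize}
\item \emph{Leaf moves.} For each leaf, and each of the $2n-5$ edges of the cladogram that remains when this leaf is removed, the leaf is moved to that edge at rate $1$.
\item \emph{Rotations.} An internal edge groups the four subtrees around it into two pairs. For each internal edge and each of the two other pairings, the tree switches to that pairing at rate $r_n$.
\end{itemize}
The uniform law on $\bT_n$ is reversible. Rotations, also called nearest neighbour interchanges, are a standard move of Markov chain Monte Carlo in phylogenetics. On their own they form the branch-rotation chain of \cite{AldousRot}.

For $r_n=0$ this is the Aldous chain, and Aldous conjectured that it converges to a diffusion on continuum trees. L\"ohr, Mytnik and Winter \cite{LMW} obtained a Feller limit on algebraic measure trees, which carry no metric. Forman, Pal, Rizzolo and Winkel \cite{FPRW} constructed the \emph{Aldous diffusion} on rooted metric trees and proved convergence of finite-dimensional distributions. Their process has continuous paths, but it is not strong Markov. At exceptional times a branch shrinks to length zero and four large subtrees meet at a point. The process then remembers how they were paired, although the metric tree does not.

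These collisions are where rotations can have a macroscopic effect, and \cite{SW} suggests the rate at which they do. Up to Poissonisation, the subtrees along a branch evolve under leaf moves as an ordered restaurant with parameters $\alpha=\theta_1=\theta_2=1/2$. By \cite{SW}, its rescaled limit is reflected at the empty state, with a one-dimensional squared Bessel process as total mass. The restaurant is empty when the branch is a single edge. This happens of the order of $\sqrt n$ times per unit time, each time for a duration of order $1/n$. So the critical rate should be $r_n\asymp\sqrt n$.

Our main result, Theorem~\ref{thm:main}, confirms this and describes all three phases. Let $[t]$ denote the tree $t\in\bT_n$ with distances divided by $\sqrt{2n}$ and the uniform measure on its leaves. If $X_n$ is stationary and $r_n/\sqrt n\to\lambda<\infty$, then
\[
([X_n(s)],s\ge0)\underset{n\to\infty}{\longrightarrow}(\cX^\lambda(s),s\ge0)\qquad\text{in distribution},
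\]
in the Skorokhod space over the Gromov--Hausdorff--Prokhorov (GHP) space. The limit is a reversible path-continuous Markov process whose stationary law is that of the Brownian CRT. Its Dirichlet form is $A+\lambda J$, where $A$ belongs to the unrooted Aldous diffusion $\cX^0$ and $J$ is an explicit integral over trees with a vertex of degree four. Informally, at every collision, on every scale, the pairing is resampled at a rate proportional to $\lambda$ with respect to local time. No two of the processes $\cX^\lambda$ are equal, even up to a linear time change.

As $\lambda\to\infty$, one might expect a process that resamples the pairing instantly, in the manner of Walsh's Brownian motion. There is no such limit. If $r_n/\sqrt n\to\infty$, however slowly, then the trees at distinct times converge to \emph{independent} CRTs.

\subsection{Further contributions}

\subsubsection{Universality}
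Theorem~\ref{thm:main} holds for every symmetric rule that rearranges a bounded neighbourhood in the tree, as in Definition~\ref{def:rule}. The limit is always a member of the same family, and we give its parameter by a finite formula.

\subsubsection{The strong Markov property cannot be restored}
Instant resampling at collisions is the obvious way to make the Aldous diffusion strong Markov on metric trees. Theorem~\ref{thm:nogo} rules out this and every comparable repair: no CRT-reversible Hunt process on the GHP space has a Dirichlet form that dominates $A$. It also shows that every non-constant bounded continuous function of the metric tree has infinite energy. It was observed in \cite{LMW} that distances do not fit a martingale problem on this time scale. Our result shows that the obstruction applies to all continuous observables.

\subsubsection{A uniform trace inequality}
A rotation can change a tree macroscopically in one step, so rotations cannot be compared with leaf moves along short paths. We prove that, at the critical rate, they are nevertheless a relatively compact perturbation of leaf moves, uniformly in $n$ (Proposition~\ref{prop:trace}). This estimate, and a rigidity property of functions that are continuous across all collisions (Proposition~\ref{prop:rigid}), are the two main ingredients.

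\subsection{Related work}
The diagonalisation of leaf moves in Section~\ref{sec:leaf} is an instance of the commutation method of Fulman \cite{Fulman}, Borodin and Olshanski \cite{BO} and Petrov \cite{Petrov}; see also \cite{FRL}. The underlying duality is in \cite{LMW}, and the applicability of the method to unlabelled cladograms is noted in \cite{FT}. The Aldous chain relaxes \cite{Schweinsberg} and mixes \cite{FT} in order $n^2$ steps. Our theorem includes $\lambda=0$, but its subject is $\lambda>0$.

The boundary behaviour of $\cX^\lambda$ is an infinite-dimensional analogue of Lejay's snapping-out Brownian motion \cite{Lejay}, and we follow Mosco's approach \cite{Mosco} to the convergence of forms. Other evolutions of the Brownian CRT include the jump process of Evans and Winter \cite{EW}, also built from a Dirichlet form, and R\'emy's diffusion of Curien and Marzouk \cite{CM}. The literature we know on rotations and on their planar analogue, flips of triangulations, concerns mixing and relaxation times; see \cite{AldousRot,AFST} and the references there.

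We treat stationary chains and initial laws with convergent densities. We do not treat arbitrary deterministic initial trees, nor the faster time scale on which the supercritical chain moves.

\subsection{Organisation of the paper}
Section~\ref{sec:model} introduces the chains and their forms, and states the results. Section~\ref{sec:forms} proves the trace inequality and the convergence of forms, and Section~\ref{sec:rigid} proves the rigidity property. Section~\ref{sec:proofs} establishes tightness and completes the proof of the limit theorem. The application to the strong Markov property is in Section~\ref{sec:appl}. An estimate on the CRT is proved in the appendix.

\section{Chains on cladograms}\label{sec:model}

Throughout, $C$ denotes a finite constant that does not depend on $n$. For a bilinear form $\cE$ we write $\cE(g)=\cE(g,g)$.

\subsection{Cladograms and the Brownian CRT}

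For $t\in\bT_n$, let $t|_I$ be the cladogram spanned by the leaves in $I\subseteq[n]$, let $t-i=t|_{[n]\setminus\{i\}}$, and let $t+x\in\bT_{n+1}$ be obtained by attaching leaf $n+1$ to the edge $x$. We use two classical facts: a cladogram is determined by its restrictions to four leaves, and rotations connect $\bT_n$.

Let $(\bM,d)$ be the Polish space of isometry classes of compact metric spaces with a probability measure, under the GHP metric \cite{Miermont}. The element $[t]\in\bM$ is the vertex set of $t$, with the graph distance divided by $\sqrt{2n}$ and the uniform measure on the leaves.

Let $\cT$ be the Brownian CRT coded by twice a standard Brownian excursion, and let $\nu$ be its law on $\bM$. Sample i.i.d.\ points from the mass measure of $\cT$, and let $T_n$ be the cladogram spanned by the first $n$. Then $T_n$ is uniform on $\bT_n$ \cite{AldousII,AldousIII}. Hence, given $T_n$, we have $T_{n+1}=T_n+x$ for a uniform edge $x$. We need a quantitative form of the almost sure convergence $[T_n]\to\cT$ of \cite{CH}. The proof is in Appendix~\ref{sec:app}.

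\begin{lemma}\label{lem:rate}
For every $q>0$, we have $\bP\big(d([T_n],\cT)>n^{-1/8}\big)=O(n^{-q})$.
\end{lemma}

We work in the Hilbert space $L=L^2(\sigma(T_n,n\ge3))$, and identify a function $g$ on $\bT_n$ with $g(T_n)\in L$. Let $H_n\subset L$ consist of the functions on $\bT_n$ that are invariant under relabelling. Let $H=L^2(\sigma(\cT))\subset L$, which we identify with $L^2(\nu)$.

Write $S_n$ for the average over permutations of $[n]$, and $S$ for conditional expectation given $\cT$. For $\varphi\in H_k$ and $n\ge k$, the function $S_n\varphi$ is the average of $\varphi$ over all $k$-leaf restrictions. By the law of large numbers for $U$-statistics, $S_n\varphi\to S\varphi$ almost surely and in $L$. We call $S\varphi$ a \emph{polynomial}. For $f\in H$ we always write
\[
f_n=\bE[f\mid T_n]\in H_n .
\]
Since $f_n\to f$, and so $Sf_n\to f$, polynomials are dense in $H$.

\subsection{Leaf moves}\label{sec:leaf}

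Let $\cL_n$ be the generator of leaf moves on $H_n$, and let $A_n(g)=-\langle g,\cL_ng\rangle$. Let $D=D_n\colon H_{n-1}\to H_n$ be the restriction of $S_n$. Its adjoint $D^*$ is conditional expectation given $T_{n-1}$. Put $a_3=0$ and $a_n=n(2n-5)$ for $n\ge4$. Then $\cL_3=0$ and, for $n\ge4$,
\begin{equation}\label{eq:gen}
\cL_n=a_n(D_nD_n^*-I),\qquad A_n(g)=a_n\bE\big[(g(T_n)-D^*g(T_{n-1}))^2\big].
\end{equation}

\begin{lemma}\label{lem:spec}
There are orthogonal decompositions $H_n=\bigoplus_{k=3}^nV_{n,k}$ and $H=\bigoplus_{k\ge3}V_k$, in which $V_{n,3}$ and $V_3$ are the constants, with the following properties.
\begin{enumerate}
\item[(i)] $-\cL_n$ acts on $V_{n,k}$ as multiplication by $a_k$.
\item[(ii)] $D_{n+1}$ maps $V_{n,k}$ onto $V_{n+1,k}$, and $D_{n+1}^*D_{n+1}=I+\cL_n/a_{n+1}$.
\item[(iii)] $S$ maps $V_{n,k}$ onto $V_k$, and $\|Sv\|^2=\sigma_{n,k}\|v\|^2$ for $v\in V_{n,k}$, where
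\[
\sigma_{n,k}=\prod_{m>n}(1-a_k/a_m)\in(0,1].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\ge4$ and $g\in H_n$, we have
\[
a_{n+1}D_{n+1}^*D_{n+1}g(t)=\sum_{x}\sum_{i\in[n+1]}g((t+x)-i).
\]
The terms with $i=n+1$ give $(2n-3)g(t)$. Fix $i\le n$. The three edges $x$ at the neighbour of $i$ each give the shape of $t$, and they correspond to a single edge of $t-i$. The other edges of $t$ correspond bijectively to the other edges of $t-i$. Hence
\[
a_{n+1}D_{n+1}^*D_{n+1}=a_nD_nD_n^*+(4n-3)I .
\]
Since $a_{n+1}-a_n=4n-3$, this is the identity in (ii), which is trivial for $n=3$.

With \eqref{eq:gen}, the identity gives $\cL_{n+1}D_{n+1}=D_{n+1}\cL_n$. It also shows that $D_{n+1}$ is injective, because $0\le-\cL_n\le a_n<a_{n+1}$. Set $V_{k,k}=\ker D_k^*$ for $k\ge4$, and $V_{n,k}=S_nV_{k,k}$. Then (i) and (ii) follow by induction. For (iii), iterate the identity in (ii) and use $S_mv\to Sv$. The spaces $V_k=SV_{k,k}$ are orthogonal because the $V_{m,k}$ are, and they span $H$ because polynomials are dense.
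\end{proof}

Write $\cP_{n,k}=\bigoplus_{j\le k}V_{n,j}$, with $\cP_{n,k}=H_n$ if $k\ge n$, and $\cP_k=\bigoplus_{j\le k}V_j$. For $f\in H$ with components $f^{(k)}\in V_k$, define the \emph{Aldous form}
\[
A(f)=\sum_ka_k\|f^{(k)}\|^2,\qquad \cD=\{f\in H\colon A(f)<\infty\}.
\]
On polynomials, the associated generator is $S\varphi\mapsto S\cL_k\varphi$, which is the generator of \cite{LMW}. With the norm $(\|f\|^2+A(f))^{1/2}$, the space $\cD$ is a Hilbert space. It embeds compactly in $H$ and contains the polynomials as a dense subspace.

The map $f\mapsto f_n$ is the adjoint of $S\colon H_n\to H$, and $\sigma_{n,k}\uparrow1$ as $n\to\infty$. Therefore
\begin{equation}\label{eq:cond}
A_n(f_n)\uparrow A(f)\quad\text{for }f\in\cD,\qquad (S\varphi)_n=\sigma_{n,k}S_n\varphi\quad\text{for }\varphi\in V_{k,k},\ n\ge k.
\end{equation}

\subsection{Local rearrangements}

A \emph{planted} cladogram has an additional unlabelled leaf, its root, and may have only one labelled leaf. Let $p\in\bT_b$, and let $B=(B_1,\ldots,B_b)$ be planted cladograms whose label sets partition $[n]$. We write $p[B]\in\bT_n$ for the tree obtained by identifying, for each $i$, the root edge of $B_i$ with the edge of $p$ at leaf $i$. Every connected set of $b-2$ internal vertices of a tree $t$ gives such a representation $t=p[B]$, which is unique up to the order of the $B_i$.

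\begin{definition}[Local rule]\label{def:rule}
A \emph{local rule} consists of an integer $b\ge4$ and a non-zero symmetric matrix $Q$ on $\bT_b$ that has non-negative entries and zero diagonal and is invariant under relabelling. Its \emph{strength} is
\[
c(Q)=\frac1{6\,(b-4)!}\sum_{p,p'\in\bT_b}Q(p,p')\,\ind\{p|_{[4]}\ne p'|_{[4]}\}.
\]
The chain $X_n$ \emph{with rule $Q$ and rate $r_n$} performs leaf moves and, for every connected set of $b-2$ internal vertices, jumps from $p[B]$ to $p'[B]$ at rate $r_nQ(p,p')$.
\end{definition}

We have $c(Q)>0$, since distinct cladograms differ on some four leaves. Rotations are the case $b=4$ with $Q=1$ off the diagonal, and have strength $1$.

The chain $X_n$ is reversible for the uniform law and commutes with relabelling. Its Dirichlet form on $H_n$ is $\cE_n=A_n+r_nR_n^Q$, where
\begin{equation}\label{eq:RQ}
R^Q_n(g)=\frac1{2\,b!\,|\bT_n|}\sum_{p,p'}Q(p,p')\sum_B\big(g(p'[B])-g(p[B])\big)^2 .
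\end{equation}
We write $\gamma_n$ for the spectral gap of $\cE_n$ on $H_n$, which is the gap of the chain of unlabelled trees.

The continuum analogue of \eqref{eq:RQ} is as follows. Let $\Delta$ be the open simplex of positive vectors $y=(y_1,\ldots,y_4)$ with sum one, and put $dy=dy_1dy_2dy_3$. Take four independent Brownian CRTs, each rooted at a point sampled from its mass measure, and give them total masses $y_1,\ldots,y_4$. Sample $k$ independent points from their union. These span a planted cladogram, possibly empty, in each of the four trees. Joining these according to $p\in\bT_4$ gives an element of $\bT_k$. For $\Phi=S\varphi$ with $\varphi\in H_k$, let $\Phi^p(y)$ be the conditional expectation of $\varphi$ at this element, given the four trees. Define
\begin{equation}\label{eq:J}
J(\Phi)=\frac1{96\,\pi^{3/2}}\int_\Delta\ \sum_{\{p,p'\}\subset\bT_4}\bE\Big[\big(\Phi^p(y)-\Phi^{p'}(y)\big)^2\Big]\prod_{i=1}^4y_i^{-3/2}\,dy ,
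\end{equation}
where the sum is over the three unordered pairs. For example, if $\Phi$ is the probability that six sampled points form three cherries, then
\[
\Phi^{12|34}(y)-\Phi^{13|24}(y)=180\,y_1y_2y_3y_4(y_1-y_4)(y_2-y_3).
\]

\subsection{The scaling limits}\label{sec:results}

\begin{theorem}[The limiting forms]\label{thm:forms}
Formula \eqref{eq:J} defines a quadratic form on polynomials with $J\le CA$, which therefore extends continuously to $\cD$. For $\lambda\in[0,\infty)$, the form $\cE^\lambda=A+\lambda J$ with domain $\cD$ is closed, and no two of these forms are proportional. The spectral gap $\gamma(\lambda)$ of $\cE^\lambda$ is concave and strictly increasing, with $\gamma(0)=42$ and $\gamma(\lambda)\to\infty$ as $\lambda\to\infty$.
\end{theorem}

\begin{theorem}[Scaling limits]\label{thm:main}
For each $\lambda\in[0,\infty)$ there is a stationary reversible Markov process $\cX^\lambda$ on $\bM$ with continuous paths, marginal law $\nu$ and Dirichlet form $(\cE^\lambda,\cD)$. Let $Q$ be a local rule, let $X_n$ be the stationary chain with rule $Q$ and rate $r_n$, and suppose that $r_n/\sqrt n\to\lambda\in[0,\infty]$.
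\begin{enumerate}
\item[(i)] If $\lambda<\infty$, then $\gamma_n\to\gamma(c(Q)\lambda)$ and
\[
([X_n(s)],s\ge0)\underset{n\to\infty}{\longrightarrow}\big(\cX^{c(Q)\lambda}(s),s\ge0\big)\qquad\text{in distribution in }\bD(\bR_+,\bM).
\]
\item[(ii)] If $\lambda=\infty$, then $\gamma_n\to\infty$. For any distinct times $s_1,\ldots,s_m$, the law of the vector $([X_n(s_1)],\ldots,[X_n(s_m)])$ converges weakly to $\nu^{\otimes m}$.
\end{enumerate}
\end{theorem}

Real trees form a closed subset of $\bM$, so $\cX^\lambda$ is tree-valued at all times.

\begin{remark}
(a) Consider the discrete-time chain that performs a uniform rotation with probability $p_n$, and a uniform leaf move otherwise. It is the chain $X_n$ observed at the rings of a Poisson clock of rate $a_n+2(n-3)r_n$, for a suitable $r_n$. If $p_n\sqrt n\to\lambda<\infty$, then $r_n/\sqrt n\to\lambda$. By (i) and the law of large numbers for the clock, this chain converges to $\cX^\lambda$ when run at $2n^2$ steps per unit time.

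(b) Suppose that $X_n(0)$ has a density $\varrho_n\in H_n$ with respect to the uniform law, and that $\varrho_n\to\varrho\in L^1(\nu)$ in $L^1$. Then the convergence in (i) holds with initial law $\varrho\nu$, as one sees by approximating $\varrho$ by bounded continuous functions.

(c) The proofs apply unchanged to a finite sum of rules, whose strengths add. This covers subtree pruning and regrafting within a bounded distance.
\end{remark}

\begin{theorem}[No strong Markov version]\label{thm:nogo}
\leavevmode
\begin{enumerate}
\item[(i)] If $F\colon\bM\to\bR$ is bounded, continuous and not $\nu$-a.e.\ constant, then $F\notin\cD$. Equivalently, for every $\lambda\in[0,\infty)$,
\[
\lim_{s\downarrow0}\frac1s\,\bE\Big[\big(F(\cX^\lambda(s))-F(\cX^\lambda(0))\big)^2\Big]=\infty .
\]
\item[(ii)] There is no conservative $\nu$-symmetric Hunt process on $\bM$, or on a Borel subset of full measure, whose Dirichlet space is contained in $\cD$.
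\end{enumerate}
\end{theorem}

The hypothesis in (ii) holds whenever the Dirichlet form dominates a positive multiple of $A$. This is the case for each $\cX^\lambda$, and for any reversible process whose form is obtained from $A$ by adding jump terms or imposing gluing conditions.

\section{Convergence of the Dirichlet forms}\label{sec:forms}

\subsection{A trace inequality}

We write a rotation as a triple $\rho=(t,e,t')$, where $t'$ arises from $t$ by changing the pairing at the internal edge $e$. We identify the edges of $t$ and $t'$ in the natural way, and put $\nabla g(\rho)=g(t')-g(t)$. For all functions $g,h$ on $\bT_n$, $n\ge4$, let
\[
R_n(g,h)=\frac1{2|\bT_n|}\sum_\rho\nabla g(\rho)\nabla h(\rho),\qquad J_n=\frac{R_n}{\kappa_n},\qquad \kappa_n=\frac{\Gamma(n-2)}{\Gamma(n-3/2)}.
\]
Thus $R_n$ is the form \eqref{eq:RQ} for rotations. Note that $\kappa_n\sim n^{-1/2}$ and $\kappa_{n+1}/\kappa_n=(2n-4)/(2n-3)$.

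For every local rule,
\begin{equation}\label{eq:compare}
R_n^Q\le CR_n .
\end{equation}
Indeed, join $p$ to $p'$ by a fixed sequence of rotations in $\bT_b$. This joins $p[B]$ to $p'[B]$ by boundedly many rotations in $\bT_n$. Each rotation of $\bT_n$ is used boundedly often, since an edge lies in boundedly many connected sets of $b-2$ vertices. The Cauchy--Schwarz inequality gives \eqref{eq:compare}.

For $g\in H_{n+1}$, $t\in\bT_n$ and an edge $x$ of $t$, put $\delta g(t,x)=g(t+x)-D^*g(t)$. By \eqref{eq:gen},
\begin{equation}\label{eq:delta}
\sum_x\delta g(t,x)=0,\qquad \bE\sum_x\delta g(T_n,x)^2=\frac{A_{n+1}(g)}{n+1}.
\end{equation}
The next lemma says that rotations nearly commute with the removal of a leaf.

\begin{lemma}\label{lem:step}
For $n\ge4$, $g\in H_{n+1}$ and $h\in H_n$,
\[
\big|J_{n+1}(g,Dh)-J_n(D^*g,h)\big|\le Cn^{-5/4}J_n(h)^{1/2}A_{n+1}(g)^{1/2}.
\]
\end{lemma}

\begin{proof}
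Since $g$ and $J_{n+1}$ are invariant under relabelling, we may replace $Dh$ by the function $u\mapsto h(u|_{[n]})$ on $\bT_{n+1}$. The rotations of $\bT_{n+1}$ that change the restriction to $[n]$ are exactly the triples $(t+x,e,t'+x)$, where $(t,e,t')$ is a rotation of $\bT_n$ and $x\ne e$. By \eqref{eq:delta},
\[
\sum_{x\ne e}g(t+x)=(2n-4)D^*g(t)-\delta g(t,e).
\]
As $|\bT_{n+1}|=(2n-3)|\bT_n|$, it follows that
\[
J_{n+1}(g,Dh)-J_n(D^*g,h)=-\frac1{(2n-4)\kappa_n}\cdot\frac1{2|\bT_n|}\sum_{\rho=(t,e,t')}\nabla h(\rho)\big(\delta g(t',e)-\delta g(t,e)\big).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:delta}, the absolute value of the right-hand side is at most
\[
\frac{R_n(h)^{1/2}}{(2n-4)\kappa_n}\Big(\frac{4A_{n+1}(g)}{n+1}\Big)^{1/2}.
\]
Now use $R_n=\kappa_nJ_n$ and $\kappa_n\sim n^{-1/2}$.
\end{proof}

\begin{proposition}[Trace inequality]\label{prop:trace}
There is a constant $C$ such that, for all $n\ge4$, $k\ge3$ and $g\in H_n$,
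\begin{align}
J_n(g)&\le Ck^{3/2}\|g\|^2&&\text{if }g\in\cP_{n,k},\label{eq:low}\\
J_n(g)&\le Ck^{-1/2}A_n(g)&&\text{if }g\perp\cP_{n,k}.\label{eq:high}
\end{align}
In particular, $J_n\le CA_n$ on $H_n$.
\end{proposition}

\begin{proof}
Fix $k\ge4$, since \eqref{eq:low} is trivial for $k=3$. Let $\eta_n$ be the maximum of $J_n$ on the unit sphere of $\cP_{n,k}$. Each tree has $2(n-3)$ rotations, so $R_n(g)\le4n\|g\|^2$. Hence $\eta_n\le Ck^{3/2}$ for $n\le2k$.

Let $n\ge2k$. On $\cP_{n,k}$, consider $Z=(D_{n+1}^*D_{n+1})^{1/2}$. By Lemma~\ref{lem:spec}, $Z^2\ge1-a_k/a_{n+1}\ge3/4$. The map $W=D_{n+1}Z^{-1}$ is an isometry from $\cP_{n,k}$ onto $\cP_{n+1,k}$, and
\[
D_{n+1}=WZ,\qquad D_{n+1}^*W=Z .
\]
Define symmetric operators $K,K'$ on $\cP_{n,k}$ by $\langle g,Kh\rangle=J_n(g,h)$ and $\langle g,K'h\rangle=J_{n+1}(Wg,Wh)$. Their largest eigenvalues are $\eta_n$ and $\eta_{n+1}$.

Let $\mu$ be the largest eigenvalue of $K'-K$, with unit eigenvector $v$. Then
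\[
\mu\langle v,Zv\rangle=\langle K'v,Zv\rangle-\langle Kv,Zv\rangle=J_{n+1}(Wv,Dv)-J_n(D^*Wv,v).
\]
We have $A_{n+1}(Wv)\le a_k\le2k^2$, so Lemma~\ref{lem:step} gives $|\mu|\le Ckn^{-5/4}\eta_n^{1/2}$. Since $\eta_{n+1}\le\eta_n+\mu$, we obtain
\[
\eta_{n+1}^{1/2}\le\eta_n^{1/2}+Ckn^{-5/4}.
\]
Summing from $2k$ onwards gives $\eta_n^{1/2}\le Ck^{3/4}$, which is \eqref{eq:low}.

If $g\perp\cP_{n,k}$, write $g=\sum_{i\ge0}g^i$, where $g^i$ collects the components in $V_{n,j}$ with $2^ik<j\le2^{i+1}k$. Then $\|g^i\|\le C(2^ik)^{-1}A_n(g)^{1/2}$. By \eqref{eq:low},
\[
J_n(g)^{1/2}\le\sum_iJ_n(g^i)^{1/2}\le C\sum_i(2^ik)^{-1/4}A_n(g)^{1/2}.
\]
This proves \eqref{eq:high}. The last claim is the case $k=3$.
\end{proof}

\subsection{The limit on polynomials}

\begin{proposition}\label{prop:poly}
For every local rule $Q$ and every $\varphi\in H_k$, we have $\sqrt n\,R_n^Q(S_n\varphi)\to c(Q)J(S\varphi)$.
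\end{proposition}

\begin{proof}
Put $g=S_n\varphi$ and $\Phi=S\varphi$. The number of planted cladograms on $m$ given labels is $m!\,2^mw_m$, where
\[
\sum_{m\ge1}w_mz^m=1-\sqrt{1-z},\qquad\sum_{m\ge1}w_m=1,\qquad w_m\sim\frac{m^{-3/2}}{2\sqrt\pi}.
\]
Also $|\bT_n|=(n-1)!\,2^{n-1}w_{n-1}$. Sorting \eqref{eq:RQ} by the sizes $n_i$ of the $B_i$ gives
\begin{equation}\label{eq:sizes}
R_n^Q(g)=\frac{2n}{w_{n-1}}\cdot\frac1{2\,b!}\sum_{p,p'}Q(p,p')\sum_{n_1+\cdots+n_b=n}\ \prod_{i=1}^bw_{n_i}\ \bE\Big[\big(g(p'[B])-g(p[B])\big)^2\Big],
\end{equation}
where the $B_i$ are now independent and uniform of sizes $n_i$. The first factor is asymptotic to $4\sqrt\pi\,n^{5/2}$.

Split the last sum into $\binom b4$ parts according to the positions of the four largest $n_i$, breaking ties by position. Consider the part in which these are $n_1,\ldots,n_4$. A set of $k$ leaves spans the same cladogram in $p[B]$ and in $p'[B]$ unless it meets at least four of the $B_i$. Hence $|g(p'[B])-g(p[B])|\le C\prod_{i\le4}(n_i/n)$, and the summand is at most $Cn^{-6}\prod_{i>4}w_{n_i}$.

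Fix $n_5,\ldots,n_b$, and let $(n_1,\ldots,n_4)/n\to y\in\Delta$. Realise $B_1,\ldots,B_4$ by sampling from four independent rooted CRTs. A uniform set of $k$ leaves avoids $B_5,\ldots,B_b$ with probability tending to one. By the law of large numbers for $U$-statistics in each of the four trees, $g(p[B])\to\Phi^{p|_{[4]}}(y)$, and likewise for $p'$. The sum over $n_1,\ldots,n_4$ is a Riemann sum in three variables, with a bounded integrand. By dominated convergence, first in this sum and then in $n_5,\ldots,n_b$, the part under consideration equals
\[
\frac{n^{-3}}{(2\sqrt\pi)^4}\Big(\mathcal I\,\ind\{p|_{[4]}\ne p'|_{[4]}\}+o(1)\Big),\qquad
\mathcal I=\int_\Delta\bE\Big[\big(\Phi^{12|34}(y)-\Phi^{13|24}(y)\big)^2\Big]\prod_{i=1}^4y_i^{-3/2}dy<\infty .
\]
Here we used that, by symmetry, every pair of distinct elements of $\bT_4$ gives the same integral. In particular, $J(\Phi)=\mathcal I/(32\pi^{3/2})$.

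After summation against $Q$, all $\binom b4$ parts have the same asymptotics, because $Q$ is invariant under relabelling. Thus
\[
\sqrt n\,R_n^Q(g)\longrightarrow\frac{4\sqrt\pi}{16\pi^2}\cdot\frac1{2\,b!}\binom b4\cdot6\,(b-4)!\,c(Q)\,\mathcal I=\frac{c(Q)\,\mathcal I}{32\pi^{3/2}}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:spec}, $S$ is injective on $H_n$, so $\Phi=S\varphi$ determines $S_n\varphi$. Hence $J(\Phi)=\lim J_n(S_n\varphi)$ depends only on $\Phi$, and is a quadratic form. Since $A_n(S_n\varphi)\to A(\Phi)$, Proposition~\ref{prop:trace} passes to the limit. So $J$ extends continuously to $\cD$, and
\begin{equation}\label{eq:limtrace}
J\le CA,\qquad J(f)\le Ck^{-1/2}A(f)\quad\text{for }f\in\cD\text{ with }f\perp\cP_k .
\end{equation}
In particular, $A\le\cE^\lambda\le(1+C\lambda)A$, and $\cE^\lambda$ is closed on $\cD$.

\subsection{Convergence of semigroups}

In this subsection, $r_n/\sqrt n\to\lambda<\infty$ and $\cE=\cE^{c(Q)\lambda}$. By \eqref{eq:compare} and Proposition~\ref{prop:trace},
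\begin{equation}\label{eq:equiv}
A_n\le\cE_n\le CA_n\qquad\text{on }H_n .
\end{equation}

\begin{proposition}\label{prop:mosco}
\leavevmode
\begin{enumerate}
\item[(i)] Let $g_n\in H_n$ be such that $\|g_n\|^2+A_n(g_n)$ is bounded. Then $(g_n)$ is relatively compact in $L$. If $g_n\to f$ along a subsequence, then $f\in\cD$ and, along this subsequence,
\[
\sqrt n\,R_n^Q(g_n)\to c(Q)J(f),\qquad\liminf\cE_n(g_n)\ge\cE(f).
\]
\item[(ii)] For $f\in\cD$, we have $\cE_n(f_n)\to\cE(f)$ and $J_n(f_n)\to J(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $g_n^k$ be the projection of $g_n$ onto $\cP_{n,k}$. Then $\|g_n-g_n^k\|\le C/k$. Moreover $g_n^k=S_n\varphi_n^k$ with $\varphi_n^k\in H_k$, and $(\varphi_n^k)_n$ is bounded by Lemma~\ref{lem:spec}(iii). As $H_k$ is finite-dimensional, any subsequence has a further subsequence along which $\varphi_n^k\to\varphi^k$ for all $k$. Along it, $g_n^k\to S\varphi^k$. Hence $g_n$ converges to some $f\in H$ whose projection onto $\cP_k$ is $S\varphi^k$.

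We have $A_n(g_n)\ge A_n(g_n^k)\to A(S\varphi^k)$. So $f\in\cD$ and $\liminf A_n(g_n)\ge A(f)$. Pointwise convergence of quadratic forms on $H_k$ is locally uniform, so Proposition~\ref{prop:poly} gives $\sqrt nR_n^Q(g_n^k)\to c(Q)J(S\varphi^k)$. Finally, by \eqref{eq:compare}, \eqref{eq:high} and \eqref{eq:limtrace},
\[
\sqrt n\,R_n^Q(g_n-g_n^k)+J(f-S\varphi^k)\le Ck^{-1/2},
\]
uniformly in $n$ and $k$. Letting $k\to\infty$ proves (i).

(ii) We have $f_n\to f$. Apply \eqref{eq:cond} and (i), both to $Q$ and to rotations.
\end{proof}

Let $P^n_s$ and $P_s$ be the semigroups of $\cE_n$ on $H_n$ and of $\cE$ on $H$.

\begin{corollary}\label{cor:semi}
If $u_n\in H_n$ and $u_n\to u\in H$, then $P^n_su_n\to P_su$ for all $s\ge0$. Moreover, $\gamma_n\to\gamma(c(Q)\lambda)$.
\end{corollary}

\begin{proof}
Let $G_n$ and $G$ be the resolvents at $1$. Then $G_nu_n$ minimises $\cE_n(g)+\|g\|^2-2\langle u_n,g\rangle$ over $H_n$, and the minimum is non-positive. So Proposition~\ref{prop:mosco}(i) applies to $(G_nu_n)$. By both parts of that proposition, every limit point minimises $\cE(f)+\|f\|^2-2\langle u,f\rangle$ over $\cD$. Hence $G_nu_n\to Gu$.

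By iteration and the Weierstrass theorem, $\psi(G_n)u_n\to\psi(G)u$ for every continuous $\psi$ on $[0,1]$. For $s>0$, take $\psi(z)=e^{-s(1/z-1)}$.

A spectral gap is the infimum of the form over centred unit vectors. Part (ii) of the proposition gives $\limsup\gamma_n\le\gamma(c(Q)\lambda)$. Part (i), applied to minimisers, gives the reverse bound for $\liminf\gamma_n$.
\end{proof}

\section{Rigidity at collisions}\label{sec:rigid}

\subsection{Boundary values}

Let $4\le k\le n$. An internal edge $e$ of $T_k$ is \emph{intact} in $T_n$ if none of the leaves $k+1,\ldots,n$ is attached to it. Given $T_k$, this has probability $\kappa_n/\kappa_k$. For $f\in H$, $t\in\bT_k$ and an internal edge $e$ of $t$, let
\[
\tau_nf(t,e)=\bE\big[f\,\big|\,T_k=t,\ e\text{ is intact in }T_n\big].
\]
Thus $\tau_kf(t,e)=f_k(t)$. The limit as $n\to\infty$ is an averaged boundary value of $f$, at trees in which the branch $e$ has collapsed.

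\begin{lemma}\label{lem:boundary}
For $f\in\cD$, the limit $\tau_\infty f=\lim_n\tau_nf$ exists. There is a universal constant $C$ such that, for all $4\le k\le n\le\infty$,
\begin{equation}\label{eq:boundary}
\bE\sum_{e\text{ internal in }T_k}\big(\tau_nf(T_k,e)-f_k(T_k)\big)^2\le\frac{C}{k}A(f).
\end{equation}
If $\Phi$ is a polynomial, then $|\tau_\infty\Phi(t,e)-\Phi_k(t)|\le C_\Phi/k$ for all $k$, all $t\in\bT_k$ and all internal edges $e$ of $t$.
\end{lemma}

\begin{proof}
By the first identity in \eqref{eq:delta}, the average of $f_{n+1}(T_n+x)$ over the edges $x\ne e$ is $f_n(T_n)-\delta f_{n+1}(T_n,e)/(2n-4)$. Hence
\begin{equation}\label{eq:incr}
\tau_{n+1}f(t,e)-\tau_nf(t,e)=-\frac{\bE\big[\delta f_{n+1}(T_n,e)\,\big|\,T_k=t,\ e\text{ is intact in }T_n\big]}{2n-4}.
\end{equation}
Intact edges of $T_k$ are distinct edges of $T_n$. So Jensen's inequality, \eqref{eq:delta} and \eqref{eq:cond} give
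\[
\bE\sum_e\big(\tau_{n+1}f(T_k,e)-\tau_nf(T_k,e)\big)^2\le\frac1{(2n-4)^2}\,\frac{\kappa_k}{\kappa_n}\,\frac{A(f)}{n+1}\le Ck^{-1/2}n^{-5/2}A(f).
\]
The square roots of these bounds sum over $n\ge k$ to at most $Ck^{-1/2}A(f)^{1/2}$. This proves convergence and \eqref{eq:boundary}.

For the last claim, we may assume that $\Phi=S\varphi$ with $\varphi\in V_{j,j}$. Adding one leaf changes the average of $\varphi$ over $j$-leaf restrictions by $O(1/n)$, uniformly. Also $\sigma_{n+1,j}-\sigma_{n,j}=O(n^{-2})$. By \eqref{eq:cond}, $|\delta\Phi_{n+1}|\le C_\Phi/n$. Now sum \eqref{eq:incr} over $n\ge k$.
\end{proof}

We say that $f\in\cD$ has \emph{matching boundary values} if $\tau_\infty f(t,e)=\tau_\infty f(t',e)$ for every rotation $(t,e,t')$ of every size.

\subsection{Functions with matching boundary values}

The idea is to slide a large subtree along a branch of a tree of size $k$. This takes about $\sqrt k$ rotations. If the boundary values match, then each rotation costs only the error in Lemma~\ref{lem:boundary}. That error is $O(k^{-1/2})$ for every $f\in\cD$, and $O(1/k)$ on a dense subspace.

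\begin{proposition}[Rigidity]\label{prop:rigid}
If $f\in\cD$ has matching boundary values, then $f$ is constant.
\end{proposition}

\begin{proof}
Fix $j\ge4$ and a rotation $(t,e,t')$ of $\bT_j$. It suffices to prove that $f_j(t)=f_j(t')$. Indeed, rotations connect $\bT_j$, so then every $f_j$ is constant, and $f_j\to f$. Constants below may depend on $j$, but not on $k$.

\emph{Step 1: routes.} Choose leaves $i_1,\ldots,i_4\in[j]$, one in each of the four subtrees around $e$, such that they are paired as $i_1i_2|i_3i_4$ in $t$ and as $i_1i_3|i_2i_4$ in $t'$. Let $k\ge j$. For $u\in\bT_k$, let $h(u)$ be the graph distance from $i_1$ to $i_4$. List in order the subtrees that branch off the path from $i_1$ to $i_4$. Exchanging two consecutive subtrees in this list is a rotation, and it preserves $h$.

Suppose that $u|_{[j]}=t$. Then the subtree $U_2$ containing $i_2$ comes before the subtree $U_3$ containing $i_3$, and the subtrees between them have no labels in $[j]$. Exchanging $U_2$ and $U_3$ gives a tree $u^*$, and $u\mapsto u^*$ is a bijection onto the set of trees that restrict to $t'$. We go from $u$ to $u^*$ by exchanges of consecutive subtrees: first move $U_2$ forwards until it has passed $U_3$, then move $U_3$ backwards to the original position of $U_2$.

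Let $N(\rho)$ be the number of trees $u$ whose route uses the rotation $\rho=(v,x,v')$ of $\bT_k$. For each $v$, at most four rotations have $N(\rho)>0$, namely those that exchange the subtree containing $i_2$ or $i_3$ with a neighbour in the list. In each of the two phases of a route, $u$ is determined by $v$ and the original position of $U_2$. Hence $N(\rho)\le2h(v)$.

When a leaf is added to $T_m$, the distance $h$ increases by one with probability $h/(2m-3)$, and is unchanged otherwise. So $\bE[h(h+1)]$ is multiplied by $(2m-1)/(2m-3)$, and $\bE[h(T_k)^2]\le Ck$. Therefore
\begin{equation}\label{eq:flow}
\frac1{|\bT_k|}\sum_\rho N(\rho)\le C\sqrt k,\qquad\frac1{|\bT_k|}\sum_\rho N(\rho)^2\le Ck .
\end{equation}

\emph{Step 2: a sequence of functionals.} For $g\in\cD$, define
\[
\ell_k(g)=\frac{|\bT_j|}{|\bT_k|}\sum_{\rho=(v,x,v')}N(\rho)\Big(\big(g_k(v')-\tau_\infty g(v',x)\big)-\big(g_k(v)-\tau_\infty g(v,x)\big)\Big).
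\]
By the Cauchy--Schwarz inequality, \eqref{eq:boundary} and the second bound in \eqref{eq:flow}, we have $|\ell_k(g)|\le CA(g)^{1/2}$ uniformly in $k$. For a polynomial $\Phi$, Lemma~\ref{lem:boundary} and the first bound in \eqref{eq:flow} give $|\ell_k(\Phi)|\le C_\Phi k^{-1/2}$. Polynomials are dense in $\cD$, so $\ell_k(g)\to0$ for every $g\in\cD$.

For our function $f$, the boundary values cancel and the sum telescopes along each route. Hence, for every $k\ge j$,
\[
\ell_k(f)=\frac{|\bT_j|}{|\bT_k|}\sum_{u\colon u|_{[j]}=t}\big(f_k(u^*)-f_k(u)\big)=f_j(t')-f_j(t).
\]
Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:kernel}
If $f\in\cD$ and $J(f)=0$, then $f$ is constant.
\end{corollary}

\begin{proof}
Let $(t,e,t')$ be a rotation of $\bT_k$. Rotating at $e$ is a bijection from the trees in $\bT_n$ that extend $t$ with $e$ intact to those that extend $t'$ with $e$ intact. Each of these sets has $|\bT_n|\kappa_n/(|\bT_k|\kappa_k)$ elements. By Jensen's inequality and Proposition~\ref{prop:mosco}(ii),
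\[
\big(\tau_nf(t',e)-\tau_nf(t,e)\big)^2\le2|\bT_k|\kappa_kJ_n(f_n)\longrightarrow2|\bT_k|\kappa_kJ(f)=0 .
\]
So $f$ has matching boundary values, and Proposition~\ref{prop:rigid} applies.
\end{proof}

\section{Proofs of the limit theorems}\label{sec:proofs}

\subsection{The limiting forms}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
The construction of $J$ and the closedness of $\cE^\lambda$ were established with \eqref{eq:limtrace}. If two of the forms were proportional, then either $J=0$ or $A$ would be a multiple of $J$. The first is excluded by Corollary~\ref{cor:kernel}, and the second by \eqref{eq:limtrace}, as $H$ is infinite-dimensional.

There is one unlabelled cladogram of each size up to five, and there are two of size six. So $V_4=V_5=\{0\}\ne V_6$, and $\gamma(0)=a_6=42$. As an infimum of non-decreasing affine functions, $\gamma$ is concave and non-decreasing.

Suppose that $\gamma$ is bounded. Then there are centred unit vectors $f^m\in\cD$ with $A(f^m)+mJ(f^m)\le C$ for all $m\ge1$. A subsequence converges weakly in $\cD$, and strongly in $H$, to a centred unit vector $f$. The form $J$ is non-negative and continuous on $\cD$, hence weakly lower semicontinuous. So $J(f)=0$, contrary to Corollary~\ref{cor:kernel}. Thus $\gamma$ is unbounded and, being concave, strictly increasing.
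\end{proof}

\subsection{Tightness}

\begin{proposition}\label{prop:tight}
If $X_n$ is stationary and $r_n/\sqrt n\to\lambda<\infty$, then the processes $[X_n]$ are tight in $\bD(\bR_+,\bM)$, and every limit point has continuous paths.
\end{proposition}

\begin{proof}
A transition changes the graph distances between the vertices that it does not involve by a bounded amount, and it moves at most one leaf far. So the jumps of $[X_n]$ are $O(n^{-1/2})$, and limit points are continuous. The one-dimensional marginals converge by Lemma~\ref{lem:rate}. By Aldous's criterion \cite[Theorems 16.10 and 16.11]{Kallenberg}, it remains to show that
\begin{equation}\label{eq:aldous}
d\big([X_n(\zeta_n+\varepsilon_n)],[X_n(\zeta_n)]\big)\to0\qquad\text{in probability},
\end{equation}
for all uniformly bounded stopping times $\zeta_n$ and all constants $\varepsilon_n\downarrow0$. Fix $s_0\ge1$ with $\zeta_n+\varepsilon_n\le s_0$ for all $n$. We use the maximal inequality for stationary reversible chains \cite[Appendix 1, Theorem 11.1]{KL}: for $g\in H_n$ and $z>0$,
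\begin{equation}\label{eq:max}
\bP\Big(\sup_{s\le s_0}|g(X_n(s))|\ge z\Big)\le\frac{3}{z}\big(\|g\|^2+s_0\cE_n(g)\big)^{1/2}.
\end{equation}

\emph{Step 1: small samples approximate the tree at all times.} Put $\bar d=d\wedge1$. For $k<n$, let $\Lambda_{n,k}=S_n\bar d([T_n],[T_k])\in H_n$. We claim that
\begin{equation}\label{eq:approx}
\bP\Big(\sup_{s\le s_0}\Lambda_{n,k}(X_n(s))>Ck^{-1/8}\Big)\le\frac Ck,\qquad\text{uniformly in }n>k .
\end{equation}
Let $k_i=(2^ik)\wedge n$. For $k_i<n$, let $\chi_i$ be the indicator of $\{d([T_{k_i}],[T_{k_{i+1}}])>2k_i^{-1/8}\}$. By the triangle inequality,
\[
\Lambda_{n,k}\le Ck^{-1/8}+\sum_iS_n\chi_i .
\]
Lemma~\ref{lem:rate} gives $\|S_n\chi_i\|^2\le Ck_i^{-6}$. Since $S_n\chi_i\in\cP_{n,k_{i+1}}$, it follows from \eqref{eq:equiv} that $\cE_n(S_n\chi_i)\le Ck_i^{-4}$. By \eqref{eq:max}, the function $S_n\chi_i$ reaches $1/k_i$ before time $s_0$ with probability at most $C/k_i$. Summing over $i$ proves \eqref{eq:approx}.

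\emph{Step 2: averages over small samples.} Fix $\varphi\in H_k$, and put $u_n=S_n\varphi$ and $v_n=P^n_{\varepsilon_n}u_n$. By the spectral theorem,
\[
\|v_n-u_n\|^2\le\varepsilon_n\cE_n(u_n)\to0,\qquad\cE_n(v_n)\le\cE_n(u_n)\to\cE(S\varphi).
\]
As $(u_n+v_n)/2\to S\varphi$, Proposition~\ref{prop:mosco}(i) gives $\liminf\cE_n((u_n+v_n)/2)\ge\cE(S\varphi)$. By the parallelogram identity, $\cE_n(v_n-u_n)\to0$. So \eqref{eq:max} shows that $(P^n_{\varepsilon_n}u_n-u_n)(X_n(\zeta_n))\to0$ in probability.

The same holds with $u_n^2$ in place of $u_n$. Indeed, $u_n^2=S_n\psi+O(1/n)$ uniformly, where $\psi\in H_{2k}$ is the symmetrised product of $\varphi$ on two disjoint sets of $k$ labels. By the strong Markov property of $X_n$ and bounded convergence,
\begin{multline}\label{eq:ustat}
\bE\Big[\big(u_n(X_n(\zeta_n+\varepsilon_n))-u_n(X_n(\zeta_n))\big)^2\Big]\\
=\bE\Big[\Big(P^n_{\varepsilon_n}(u_n^2)-u_n^2-2u_n\big(P^n_{\varepsilon_n}u_n-u_n\big)\Big)(X_n(\zeta_n))\Big]\to0 .
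\end{multline}

\emph{Step 3: conclusion.} Fix $\xi\in\bM$, and let $F_\xi=\bar d(\cdot,\xi)$ and $\varphi=F_\xi([\,\cdot\,])\in H_k$. Then $|F_\xi([u])-S_n\varphi(u)|\le\Lambda_{n,k}(u)$ for $u\in\bT_n$. Combining \eqref{eq:approx} and \eqref{eq:ustat}, and letting $k\to\infty$, we see that the increment of $F_\xi([X_n])$ over $[\zeta_n,\zeta_n+\varepsilon_n]$ tends to zero in probability.

Now let $M_k$ be the finite set $\{[t]\colon t\in\bT_k\}$. For $u,u'\in\bT_n$, we have $\bar d([u],M_k)\le\Lambda_{n,k}(u)$, and hence
\[
\bar d([u],[u'])\le2\Lambda_{n,k}(u)+\max_{\xi\in M_k}\big|F_\xi([u])-F_\xi([u'])\big| .
\]
Together with \eqref{eq:approx}, this proves \eqref{eq:aldous}.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $F_1,\ldots,F_m$ be bounded and continuous on $\bM$, and let $s_1<\cdots<s_m$. By Lemma~\ref{lem:rate}, the functions $F_i([T_n])\in H_n$ converge boundedly and almost surely to $F_i(\cT)$. Applying Corollary~\ref{cor:semi} repeatedly gives
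\[
\bE\prod_{i=1}^mF_i([X_n(s_i)])\longrightarrow\int F_1\,P_{s_2-s_1}\big(F_2\,P_{s_3-s_2}(\cdots P_{s_m-s_{m-1}}F_m)\big)\,d\nu .
\]
With Proposition~\ref{prop:tight}, this shows that $[X_n]$ converges in distribution to a path-continuous process with these finite-dimensional distributions. As limits of Markov operators, the $P_s$ are Markov operators on $L^2(\nu)$, and they are symmetric. So the limit is a stationary reversible Markov process with Dirichlet form $\cE^{c(Q)\lambda}$. Rotations with $r_n=\lambda\sqrt n$ yield $\cX^\lambda$ for every $\lambda$. The convergence of the gaps is part of Corollary~\ref{cor:semi}.

(ii) For each finite $\lambda'$, we have $\cE_n\ge A_n+\lambda'\sqrt nR_n^Q$ for all large $n$. By (i), $\liminf\gamma_n\ge\gamma(c(Q)\lambda')$. Theorem~\ref{thm:forms} now gives $\gamma_n\to\infty$. Since $\|P^n_su-\bE u\|\le e^{-\gamma_ns}\|u\|$ for $u\in H_n$, the expectation in the last display converges to $\prod_i\int F_i\,d\nu$.
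\end{proof}

\section{Application to the strong Markov property}\label{sec:appl}

The metric tree cannot see how four colliding subtrees are paired. We show that this forces continuous, and even quasi-continuous, functions in $\cD$ to have matching boundary values.

Fix a rotation $(t,e,t')$ of $\bT_k$. Constants in this section may depend on $k$. Let $\nu_n$ be the conditional law of $\cT$ given that $T_k=t$ and that $e$ is intact in $T_n$. Define $\nu_n'$ in the same way from $t'$. These measures are absolutely continuous with respect to $\nu$, and
\[
\nu_n(f)=\tau_nf(t,e),\qquad\nu'_n(f)=\tau_nf(t',e).
\]
By \eqref{eq:boundary}, uniformly in $n$,
\begin{equation}\label{eq:capacity}
|\nu_n(f)|+|\nu_n'(f)|\le C\big(\|f\|^2+A(f)\big)^{1/2},\qquad f\in\cD .
\end{equation}

\begin{lemma}\label{lem:merge}
For every bounded continuous $F\colon\bM\to\bR$, we have $\nu_n(F)-\nu_n'(F)\to0$.
\end{lemma}

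\begin{proof}
The conditioning events have probability at least $n^{-1/2}/C$. By Lemma~\ref{lem:rate}, under either conditioning, $d([T_n],\cT)\le n^{-1/8}$ with probability $1-O(1/n)$. Rotating at $e$ couples the two conditional laws of $T_n$ in such a way that the rescaled trees are at distance $O(n^{-1/2})$. So the Prokhorov distance between $\nu_n$ and $\nu_n'$ tends to zero. It remains to show that $(\nu_n)$ is tight.

For $k\le l\le n$, the conditional law of $T_l$ is its law given that $T_k=t$ and that $e$ is intact in $T_l$. This law has density at most $C\sqrt l$ with respect to the uniform law. By Lemma~\ref{lem:rate}, for $k\le l<l'\le(2l)\wedge n$, the event $\{d([T_l],[T_{l'}])>2l^{-1/8}\}$ therefore has conditional probability at most $C/l$. Chaining along the sizes $m,2m,4m,\ldots,n$ gives
\[
\nu_n\big\{\xi\colon d(\xi,M_m)>Cm^{-1/8}\big\}\le C/m,\qquad k\le m\le n .
\]
The sets $M_m$ are finite and $\bM$ is Polish, so $(\nu_n)$ is tight.
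\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
(i) By Lemma~\ref{lem:merge}, a bounded continuous function in $\cD$ has matching boundary values. By Proposition~\ref{prop:rigid}, it is $\nu$-a.e.\ constant. By the spectral theorem, the limit in the statement is $2\cE^\lambda(F)$ if $F\in\cD$, and is infinite otherwise.

(ii) Suppose that $Y$ is such a process, with Dirichlet form $(\cE^Y,\cD^Y)$ and $\cD^Y\subseteq\cD$. By the closed graph theorem,
\begin{equation}\label{eq:graph}
\|g\|^2+A(g)\le C\big(\|g\|^2+\cE^Y(g)\big),\qquad g\in\cD^Y .
\end{equation}
The Dirichlet form of a symmetric Hunt process on a Borel subset of a Polish space is quasi-regular; see \cite[Chapter IV]{MR} or \cite[Theorem 1.5.3]{CF}. As $1\in\cD^Y$, this has the following consequence. Every bounded $f\in\cD^Y$ has a version such that, for each $\varepsilon>0$, there are a compact set $K$ on which $f$ is continuous and a function $u\in\cD^Y$ with
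\[
u\ge\ind_{\bM\setminus K}\quad\nu\text{-a.e.},\qquad\|u\|^2+\cE^Y(u)\le\varepsilon^2 .
\]
Assume that $|f|\le1$. By Tietze's theorem, there is a continuous function $F$ on $\bM$ with $|F|\le1$ and $F=f$ on $K$. Then $|f-F|\le2u$ almost everywhere. By \eqref{eq:capacity} and \eqref{eq:graph},
\[
|\nu_n(f)-\nu_n'(f)|\le|\nu_n(F)-\nu_n'(F)|+C\varepsilon .
\]
Let $n\to\infty$, using Lemma~\ref{lem:merge}, and then let $\varepsilon\to0$. This gives $\tau_\infty f(t,e)=\tau_\infty f(t',e)$. The rotation was arbitrary, so $f$ is constant by Proposition~\ref{prop:rigid}. But the bounded elements of a Dirichlet space are dense in $L^2(\nu)$, which is a contradiction.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:rate}}\label{sec:app}

Call a sequence of events \emph{likely} if the complements have probability $O(n^{-q})$ for every $q$. Let the sampled points of $\cT$ be the images of i.i.d.\ uniform variables on $[0,1]$, and let $U_{(1)}<\cdots<U_{(n)}$ be the first $n$ of these in increasing order.

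The $1/3$-H\"older norm of the Brownian excursion has moments of all orders, so it is likely to be at most $n^{0.01}$. By the Dvoretzky--Kiefer--Wolfowitz inequality, it is likely that $\max_i|U_{(i)}-i/n|\le n^{-0.45}$. The map that sends $((i-1)/n,i/n]$ to $U_{(i)}$ pushes Lebesgue measure to the empirical measure. On the two events above, it moves the corresponding points of $\cT$ by at most $Cn^{-0.14}$. Hence $\cT$ is within GHP distance $Cn^{-0.14}$ of the vertex set of $T_n$, equipped with the metric of $\cT$ and the uniform measure on the leaves. Moreover, $\cT$ has diameter at most $Cn^{0.01}$.

It remains to compare this metric with the graph distance. Given $T_n$, the lengths in $\cT$ of its $2n-3$ edges have a joint density proportional to $ze^{-z^2/2}$, where $z$ is their sum. This is \cite[Lemma 21 and Corollary 22]{AldousIII}, combined with invariance under re-rooting at a sampled point \cite{AldousII}. So the total length $L_n$ satisfies $L_n^2/2\sim\mathrm{Gamma}(n-1,1)$. On an extended probability space, the edge lengths are $\theta_nE_x$, where the $E_x$ are i.i.d.\ standard exponential variables, independent of $T_n$, and $\theta_n=L_n/\sum_xE_x$.

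By Bernstein's inequality, it is likely that $|\theta_n\sqrt{2n}-1|\le n^{-0.49}$. By the same inequality and a union bound over $O(n^2)$ paths, it is likely that every path of $T_n$ satisfies
\[
\Big|\sum_{x\text{ on the path}}E_x-h\Big|\le n^{0.01}\sqrt h ,
\]
where $h$ is its number of edges. The bound on the diameter then forces $h\le Cn^{0.51}$ for all paths. Therefore
\[
\Big|\theta_n\sum_{x\text{ on the path}}E_x-\frac h{\sqrt{2n}}\Big|\le\theta_nn^{0.01}\sqrt h+h\Big|\theta_n-\frac1{\sqrt{2n}}\Big|\le Cn^{-0.235}.
\]
Altogether, it is likely that $d([T_n],\cT)\le Cn^{-0.14}$, which is smaller than $n^{-1/8}$ for large $n$. \qed

\end{document}
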